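\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\Fal}{\mathrm{Fal}}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
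\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}

\title[Heights of isogenous hyperbolic curves]{The order of growth of the Faltings height in an isogeny class of hyperbolic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a hyperbolic curve over $\Qbar$. Javanpeykar bounded the Faltings height of a curve $Y$ isogenous to $X$ exponentially in the Euler characteristic of $Y$. We prove an explicit quadratic bound, and we show that quadratic growth occurs for every $X$. For projective curves the bound is linear in the Faltings height of $X$, with the best possible coefficient.
\end{abstract}

\maketitle

\section{Introduction}
In this paper we determine how fast the Faltings height can grow in an isogeny class of hyperbolic curves. A curve $X$ is \emph{hyperbolic} if its Euler characteristic $e(X)$ is negative. An \emph{isogeny} from $X$ to $Y$ consists of a curve $C$ and finite \'etale morphisms $\pi_X:C\to X$ and $\pi_Y:C\to Y$.

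By a theorem of Mochizuki \cite{Mochi}, an isogeny class of hyperbolic curves over $\Qbar$ has only finitely many members of given Euler characteristic. Javanpeykar \cite[Theorem 1.1]{J2} made this effective by showing that
\begin{equation}\label{eq:old}
h_{\Fal}(Y)\leq 10^{338}\,2^{14|e(X)|+14|e(Y)|}\,\bigl(e(X)e(Y)\deg_B(X)\bigr)^6
\end{equation}
whenever $Y$ is isogenous to $X$. Here $h_{\Fal}(Y)$ is the stable Faltings height of the smooth compactification $\overline Y$. The Belyi degree $\deg_B(X)$ is the least degree of a finite map $\overline X\to\PP^1$ which is unramified outside $\{0,1,\infty\}$ and sends $\overline X\setminus X$ into this set. When $Y$ is itself an \'etale cover of $X$, the main theorem of \cite{J1} gives a bound of order $|e(Y)|^6$. We know of no better published bounds in this generality.

Our first result is quadratic in $e(Y)$ and linear in the Belyi degree. It also allows the Belyi map to be replaced by any map to $\PP^1$. We write $g_Y$ for the genus of $\overline Y$, so that $g_Y\leq|e(Y)|$, and $h$ for the absolute logarithmic Weil height.

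\begin{theorem}\label{thm:all}
Let $X$ be a hyperbolic curve over $\Qbar$ and let $Y$ be isogenous to $X$. Then
\[h_{\Fal}(Y)\leq g_Y\bigl(2\deg_B(X)+500\,|e(Y)|\bigr).\]
More generally, if $\beta:\overline X\to\PP^1$ is finite, and if its branch points and $\beta(\overline X\setminus X)$ are among the distinct points $a_1,\dots,a_s,\infty$, then
\[h_{\Fal}(Y)\leq g_Y\Bigl(\sum_{i=1}^s h(a_i)+2(s-1)\deg\beta+500\,|e(Y)|\Bigr).\]
\end{theorem}

For abelian varieties, Faltings \cite{Fa} compares the heights of two isogenous objects directly. One would like to do the same for curves. This is impossible for affine curves, as $h_{\Fal}$ ignores the punctures: every elliptic curve minus its $2$-torsion covers a four-punctured line. For projective curves we obtain the following comparison.

\begin{theorem}\label{thm:proj}
If $X$ and $Y$ are isogenous projective hyperbolic curves over $\Qbar$, then
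\[\frac{h_{\Fal}(Y)}{g_Y}\leq 3\,\frac{h_{\Fal}(X)}{g_X-1}+200\,|e(Y)|.\]
The coefficient $3$ cannot be lowered, even if the last term is replaced by an arbitrary function of $g_X$ and $g_Y$.
\end{theorem}

Our main result is that the dependence on $e(Y)$ in these theorems has the right order in \emph{every} isogeny class.

\begin{theorem}\label{thm:sharp}
For every hyperbolic curve $X$ over $\Qbar$ there is a constant $c_X>0$ such that, for all sufficiently large $n$,
\[c_Xn^2\leq\max\{h_{\Fal}(Y)\ :\ Y\text{ is isogenous to }X,\ |e(Y)|\leq n\}\leq 500\,n^2.\]
If $X$ is projective of genus $g$, then, as $d\to\infty$, its connected \'etale covers of degree $d$ have Faltings height at most $(1+o(1))(g-1)d^2$. Their mean Faltings height, taken over the open subgroups of index $d$ in $\pi_1(X)$, is at least $(\frac1{96}-o(1))(g-1)d^2$.
\end{theorem}

We do not determine the leading constant in Theorem \ref{thm:sharp}, and we have not optimized the numbers $500$ and $200$.

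All three theorems come from studying the different of an \'etale cover along the closed fibres of a model. For the upper bounds we construct an isogeny with small different. As in \cite{Mochi, J2}, we treat arithmetic curves separately, using Takeuchi's subgroup $\Gamma^{(2)}$, Shimizu's volume formula and Odlyzko's discriminant bound. The exponential factor in \eqref{eq:old} comes from the index of $\Gamma^{(2)}$, but the different of the corresponding cover turns out to be bounded. We then use Bost's slope method \cite{Bost2} and an inequality of Bost and Moriwaki \cite{Bost1, Mor}.

The lower bound is harder, since a general projective curve has no explicit covers to compute with. We show that, for each prime $p$ with $d/2<p\leq d$, asymptotically at least half of the covers of degree $d$ have bad reduction. We also show that bad reduction forces the different to be large. Each such prime then contributes a multiple of $p\log p$ to the mean height. The local analysis follows ideas of Raynaud \cite{Ray} and Wewers \cite{We}, and the idea of counting covers in characteristic $p$ by degeneration is used by Bouw and Osserman \cite{BO}.

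\subsection{Conventions}
Curves are smooth, quasi-projective and connected, unless they are called stable or semistable. We fix an embedding $\Qbar\subset\CC$. For a place $v$ of a number field $K$, the absolute value $|\cdot|_v$ extends the usual one on $\QQ_v$, and $n_v=[K_v:\QQ_v]/[K:\QQ]$. If $\cX$ is a semistable model of $\overline X$ over $\OO_K$, then
\[h_{\Fal}(X)=\frac{\widehat{\deg}\det H^0(\cX,\omega_{\cX})}{[K:\QQ]},\qquad\text{where }\|\alpha\|^2=\frac i2\int\alpha\wedge\overline\alpha .\]
Chebyshev's function $\psi(d)=\log\operatorname{lcm}(1,\dots,d)$ satisfies $\psi(d)\sim d$ and $\psi(d)\leq1.04\,d$; see \cite[Theorem 12]{RS}.

\section{The different of a finite morphism}\label{sec:diff}
In this section we attach to a finite morphism $f$ a number $w(f)$ measuring its wild ramification. It is built from the different function studied in \cite{CTT}.

Let $X$ be a curve over $\Qbar$. A \emph{vertical place} $x$ of $X$ above a prime $p$ is an absolute value on $\Qbar(X)$ with $|p|_x=1/p$ whose residue field $\kappa(x)$ is transcendental over $\Fbar$. By the semistable reduction theorem, these are the absolute values attached to components of closed fibres of semistable models. A \emph{coordinate} at $x$ is a function $t$ with $|t|_x=1$ whose residue is a separating element of $\kappa(x)$. Such a function is \'etale at the generic point of the component. Hence the operators $\partial_t^j/j!$ do not increase $|\cdot|_x$, and they reduce to the Hasse derivatives of $\kappa(x)$.

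It follows that the norm $\|u\,dt\|_x=|u|_x$ does not depend on $t$, and that $\|du\|_x\leq|u|_x$. The dualizing sheaf of any semistable model $\cX$ is \'etale locally generated by a form $du$ or $du/u$ with $u$ regular. Therefore
\begin{equation}\label{eq:int}
\|\alpha\|_x\leq1\quad\text{if $\alpha$ is a section of $\omega_{\cX}$ near the centre of $x$ on $\cX$.}
\end{equation}

Let $f:C\to X$ be finite, let $y$ be a vertical place of $C$, and let $s$ be a coordinate at its restriction $f(y)$. Define
\[\delta_f(y)=-\log\|f^*ds\|_y\geq0,\qquad w_p(f)=\sup_{y\text{ above }p}\delta_f(y),\qquad w(f)=\sum_pw_p(f).\]
Thus $\delta_f(y)$ is the valuation of the different at $y$. The chain rule gives $w(f\circ f')\leq w(f)+w(f')$. The first two parts of the next lemma are a form of Lenstra's bound \cite[Proposition 4.1.1]{J1}.

\begin{lemma}\label{lem:w}
Let $f:C\to X$ be a finite morphism of curves over $\Qbar$.
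\begin{enumerate}
\item We have $w(f)\leq\psi(\deg f)$.
\item If $f$ is Galois, then $w(f)\leq\log\deg f$.
\item If $f$ is Galois with group of exponent two, then $w(f)\leq\log4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t$ and $s$ be coordinates at $y$ and $x=f(y)$, and let $m$ be the inseparable degree of $\kappa(y)/\kappa(x)$. The residue of $s$ is the $m$-th power of a separating element of $\kappa(y)$, so $|\partial_t^ms/m!|_y=1$. Hence
\[|m|_y=\Bigl|\frac{\partial_t^{m-1}}{(m-1)!}\,\partial_ts\Bigr|_y\leq|\partial_ts|_y,\]
that is, $\delta_f(y)\leq\log m$. Now $m$ is a power of $p$ not exceeding $\deg f$, and it divides $\deg f$ if $f$ is Galois. This proves (1) and (2).

For (3), put $F=\Qbar(X)$ and $E=\Qbar(C)$, and consider the ring homomorphism
\[\tau:E\to E[[z]],\qquad\tau(u)=\sum_j(4z)^j\partial_s^ju/j!.\]
The series whose coefficients are bounded for $|\cdot|_y$ form a ring, on which the supremum norm is multiplicative. For $u\in F^\times$ we have $\tau(u)=u(1+4q)$, where $q\in zF[[z]]$ has norm at most $1$. If $\sqrt u\in E$, then $\tau(\sqrt u)=\sqrt u\,(1+4q)^{1/2}$ is bounded, because $(1+4q)^{1/2}\in\mathbb Z[[q]]$. Such square roots generate $E$, so $\tau(E)$ consists of bounded series. By weak approximation we may take $t$ integral over the valuation ring of $x$. Then $\tau(t)$ satisfies a monic equation with coefficients of norm at most $1$, so it has norm at most $1$. In particular $|4\,\partial_st|_y\leq1$, which means that $\delta_f(y)\leq-\log|4|_y$.
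\end{proof}

\section{Isogenies with small different}
We now construct an isogeny for which $w(\pi_X)$ is bounded in terms of $e(Y)$ alone. The maximal orders attached to two isogenous arithmetic curves need not be conjugate. To compare them we use a special case of a theorem of Chalk \cite{Chalk}.

\begin{lemma}\label{lem:chalk}
In a totally real number field $F$ of discriminant $d_F$, every narrow ideal class contains an integral ideal of norm at most $\sqrt{d_F}$.
\end{lemma}
\begin{proof}
Let $\fb$ be an ideal in the inverse class, and let $x\in\fb$ be totally positive of least norm. If $N(x)>\sqrt{d_F}\,N(\fb)$, Minkowski's theorem gives a non-zero $y\in\fb$ with $|y|<x$ at all real places. Then $x\pm y$ are totally positive and $N(x+y)N(x-y)<N(x)^2$, a contradiction. So $x\fb^{-1}$ is as required.
\end{proof}

\begin{lemma}\label{lem:isog}
Let $X$ and $Y$ be isogenous hyperbolic curves over $\Qbar$, and put $n=|e(Y)|$. There is an isogeny $(\pi_X,\pi_Y)$ from $X$ to $Y$ with
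\[w(\pi_X)\leq48n+282,\qquad\log\deg\pi_Y\leq1.07\,|e(X)|+5n+286.\]
\end{lemma}
\begin{proof}
Finite \'etale covers of $X_\CC$ descend to $\Qbar$, and so do their finite \'etale maps to $Y_\CC$, as there are finitely many such maps on each cover. We may thus work with commensurable uniformizing groups $\Gamma_X,\Gamma_Y\subset\PSL_2(\RR)$. The orbifold Euler characteristic of a lattice is at most $-1/42$. Hence $\Gamma_Y$ has index at most $42n$ in any lattice containing it. Note also that $\deg\pi_Y=\deg\pi_X\cdot|e(X)|/n$.

If $X$ is not arithmetic, the commensurator of $\Gamma_X$ is a lattice containing both groups, by Margulis's theorem. As in \cite[Lemma 4.1]{J2}, the group $\Gamma_X\cap\Gamma_Y$ gives an isogeny with $\deg\pi_X\leq42n$. Both bounds follow, using Lemma \ref{lem:w}(1).

Suppose that $X$ is arithmetic. We use the standard theory; see \cite{Borel, MR}. There is a quaternion algebra $A$ over a totally real field $F$ of degree $r$, split at exactly one real place, such that the commensurator is $A^+/F^\times$. Here $A^+$ is the group of elements of totally positive reduced norm. For an order $\OO$, let $P\OO^1$ be the image of its group of elements of reduced norm one. Each lattice $\Gamma$ in the commensurability class stabilizes a vertex or an edge of the Bruhat--Tits tree at each split prime, and so normalizes an Eichler order $\cE$ of squarefree level. If $\gamma\in A^+$ represents an element of $\Gamma$, then $\gamma^2/\nrd(\gamma)\in\cE$. Thus the subgroup $\Gamma^{(2)}$ generated by squares lies in $P\cE^1$.

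Let $\cE$ be such an order for $\Gamma_Y$ and let $\fn$ be its level. Choose maximal orders $\OO_Y\supset\cE$ and $\OO_X$ with $\Gamma_X^{(2)}\subset P\OO_X^1$. By strong approximation, the reduced norm identifies $A^+\backslash\widehat A^\times/\widehat\OO_X^\times$ with the narrow class group of $F$. By Lemma \ref{lem:chalk}, after conjugating $\Gamma_Y$, $\cE$ and $\OO_Y$ by an element of $A^+$, we have $\widehat\OO_Y=b\,\widehat\OO_Xb^{-1}$, where $b\in\widehat\OO_X$ and $\nrd(b)$ generates an ideal $\fa$ of norm at most $\sqrt{d_F}$. Since $\nrd(b)b^{-1}\in\widehat\OO_X$, we get $\fa\OO_X\subset\OO_Y$, and so $\fa\fn\OO_X\subset\cE$. Hence the principal congruence subgroup $\Lambda\subset P\OO_X^1$ of level $\fa\fn$ lies in $P\cE^1$. It is normal in $P\OO_X^1$, of index at most $N(\fa\fn)^4$.

The group $\Gamma_Y$ is generated by $n+2$ elements, so $[\Gamma_Y:\Gamma_Y^{(2)}]\leq2^{n+2}$. Shimizu's formula for the Euler characteristic of $P\cE^1$ therefore gives
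\[\frac{4d_F^{3/2}\zeta_F(2)}{(2\pi)^{2r}}\prod_{\fp\mid\operatorname{disc}A}(N\fp-1)\prod_{\fp\mid\fn}(N\fp+1)\leq2^{n+2}n.\]
By \cite[Theorem 1]{Od} we have $d_F\geq50^r\exp(-70)\geq(2\pi)^{2r}\exp(-70)$. Using $\log n\leq0.37n$, we obtain
\[\log N(\fa\fn)\leq\log\bigl(\sqrt{d_F}\,N\fn\bigr)\leq70+n\log2+\log n\leq70+1.07n.\]

Let $\pi_X$ be the cover given by the last group in the chain
\[\Gamma_X\ \supset\ \Gamma_X^{(2)}\ \supset\ \Gamma_X^{(2)}\cap\Lambda\ \supset\ \Gamma_X^{(2)}\cap\Lambda\cap\Gamma_Y.\]
The first step is Galois of exponent two and degree at most $2^{|e(X)|+2}$. The second is Galois of degree at most $N(\fa\fn)^4$. The third has degree at most $42n$, because $\Lambda$ lies in the lattice $\Gamma_Y\cdot P\cE^1$. By Lemma \ref{lem:w},
\begin{align*}
w(\pi_X)&\leq\log4+4(70+1.07n)+1.04\cdot42n,\\
\log\deg\pi_Y&\leq(|e(X)|+2)\log2+4(70+1.07n)+\log(42|e(X)|).
\end{align*}
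These inequalities imply the lemma.
\end{proof}

\section{The Faltings height and the hyperbolic metric}
In this section we compare the Faltings height with a height that behaves well in \'etale covers. Let $X$ be a projective curve of genus $g\geq2$ over $\Qbar$, with stable model $\cX$ over $\OO_K$. Give $\omega_{\cX}$ the hyperbolic metric, normalized by $\|dz\|_{\hyp}^2=2(\operatorname{Im}z)^2$ on the upper half-plane, and put
\[h_{\hyp}(X)=\frac{\overline\omega_{\cX,\hyp}^{\,2}}{4(g-1)[K:\QQ]}.\]

\begin{lemma}\label{lem:comp}
We have $\dfrac{h_{\Fal}(X)}g\leq h_{\hyp}(X)\leq\dfrac{3h_{\Fal}(X)}{g-1}+15$.
\end{lemma}
\begin{proof}
At each complex embedding let $\alpha_1,\dots,\alpha_g$ be an orthonormal basis of holomorphic forms, and put $\|\alpha\|_{\can}^2=|\alpha|^2/\sum|\alpha_i|^2$. Refining a result of Bost, Moriwaki \cite[Corollary 2.3]{Mor} proved that
\[\overline\omega_{\cX,\can}^{\,2}\geq\frac{4(g-1)}g\,[K:\QQ]\,h_{\Fal}(X).\]
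We have $\|\cdot\|_{\hyp}=\exp(u)\|\cdot\|_{\can}$, where $\exp(2u)=\sum\|\alpha_i\|_{\hyp}^2$. Let $\mu$ be the curvature form of $\|\cdot\|_{\hyp}$, a positive multiple of the hyperbolic area form. The contribution of our embedding to $\overline\omega_{\cX,\hyp}^{\,2}-\overline\omega_{\cX,\can}^{\,2}$ is
\[-\int u\Bigl(2\mu+\frac i\pi\partial\bar\partial u\Bigr)=-2\int u\,\mu+\frac i\pi\int\partial u\wedge\bar\partial u.\]
The mean of $\exp(2u)$ with respect to $\mu$ is $g/(2\pi(g-1))<1$. By Jensen's inequality both terms on the right are non-negative. This proves the first inequality.

For the second we use the arithmetic Riemann--Roch theorem of Deligne and Gillet--Soul\'e, in the form of \cite[Theorem A]{Fr} with no marked points. It reads
\begin{multline*}
4(g-1)h_{\hyp}(X)+\Delta=12h_{\Fal}(X)+6g\log\pi-6\log(2g-2)\\
+\log C_g+6\log E_g+6\sum_{v\mid\infty}n_v\log Z_v'(1).
\end{multline*}
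Here $\Delta\geq0$ is the contribution of the singular fibres, $Z_v$ is the Selberg zeta function of $X_v(\CC)$, and
\begin{align*}
\log C_g&=(2g-2)\bigl(\zeta'(-1)/\zeta(-1)+\tfrac12\bigr)\leq5(g-1),\\
\log E_g&=\tfrac{g+2}3\log2+(2g-2)\bigl(2\zeta'(-1)-\tfrac14+\tfrac12\log2\pi\bigr)\leq1.7(g-1).
\end{align*}
Write $Z=Z_v$, and let $0=\lambda_0<\lambda_1\leq\cdots$ be the Laplace eigenvalues. The resolvent form of the trace formula \cite[Chapter 2]{Hej} is
\[\frac{Z'(s)}{(2s-1)Z(s)}-\frac{Z'(2)}{3Z(2)}=\sum_{j\geq0}\Bigl(\frac1{\lambda_j+s(s-1)}-\frac1{\lambda_j+2}\Bigr)-(2g-2)\sum_{j\geq0}\Bigl(\frac1{s+j}-\frac1{2+j}\Bigr).\]
For $1<s\leq2$, the terms of the first sum are non-negative and the second sum is at most $1$. The Euler product gives $0<Z(2)<1$ and $Z'(2)>0$. Hence
\[\frac d{ds}\log\frac{Z(s)}{s(s-1)}\geq-(2s-1)\bigl(2g-\tfrac32\bigr).\]
Integrating from $1$ to $2$ yields $\log Z'(1)\leq4g-3\leq5(g-1)$. As $6g\log\pi\leq14(g-1)$, we conclude that $4(g-1)h_{\hyp}(X)\leq12h_{\Fal}(X)+60(g-1)$.
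\end{proof}

\begin{lemma}\label{lem:cover}
Let $f:C\to X$ be a finite \'etale morphism of projective hyperbolic curves, defined over a number field $K$ over which both have stable reduction. Then
\[0\leq\frac1{2\deg f}\sum_vn_v\sum_y\,[\kappa(y):\kappa(f(y))]\,\delta_f(y)\leq h_{\hyp}(C)-h_{\hyp}(X)\leq w(f).\]
Here $v$ runs over the finite places where $X$ has good reduction, each with a chosen extension to $\Qbar$, and $y$ runs over the vertical places of $C$ lying over the smooth fibre $\cX_v$.
\end{lemma}
\begin{proof}
We may enlarge $K$ so that the components and nodes of all closed fibres are rational. By \cite[Proposition 4.4]{LL}, $f$ extends to a morphism $\cC\to\cX$ of stable models, not necessarily finite. Let $V$ be the divisor of $df$, viewed as a rational section of $\omega_{\cC}\otimes f^*\omega_{\cX}^{-1}$. It is vertical, and it is effective by \eqref{eq:int}. Since $df$ is an isometry for the hyperbolic metrics,
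\[4(g_C-1)[K:\QQ]\bigl(h_{\hyp}(C)-h_{\hyp}(X)\bigr)=V\cdot\omega_{\cC}+V\cdot f^*\omega_{\cX}.\]
Both line bundles have non-negative degree on every vertical component. If a component $y$ of $\cC_v$ is not contracted by $f$, its multiplicity $m_y$ in $V$ satisfies $m_y\log N(v)=[K:\QQ]\,n_v\delta_f(y)$. Keeping only the contribution of these components to $V\cdot f^*\omega_{\cX}$ gives the lower bound.

For the upper bound it suffices to show that the largest multiplicity of $V$ in $\cC_v$ is attained on a component that is not contracted. If this fails, some contracted component $\Gamma$ of largest multiplicity meets a component of smaller multiplicity. As the fibre is reduced, we then have $V\cdot\Gamma<0$. But $V\cdot\Gamma=\omega_{\cC}\cdot\Gamma>0$.
\end{proof}

\section{Covers in characteristic $p$}\label{sec:charp}
In this section $p$ is an odd prime and $p\leq d<2p$. A \emph{cover} of a marked curve has degree $d$, may be disconnected, is tame over the marked points and is \'etale elsewhere. We count each cover with weight the inverse of its number of automorphisms. Our aim is to show that a positive proportion of the covers in characteristic zero is missing in characteristic $p$.

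Call a stable marked curve \emph{totally degenerate} if the normalization of each component is a projective line with exactly three special points. The next lemma is an equal characteristic counterpart of Wewers's result that the deformation datum of a three point cover is logarithmic \cite{We}.

\begin{lemma}\label{lem:degen}
Let $k$ be algebraically closed of characteristic $p$. Let $(\cX_0,D)$ be a stable marked curve over $k[[\varpi]]$ with smooth generic fibre and totally degenerate closed fibre. Then the semistable reduction of any cover of its geometric generic fibre is a tame admissible cover.
\end{lemma}
\begin{proof}
After a finite extension, the cover extends to a finite morphism $f:(\cY,E)\to(\cX,D)$ of semistable marked models. We may assume that $\cX$ dominates $\cX_0$, that all components are smooth, and that the nodes of $\cY$ are the preimages of the nodes of $\cX$; see \cite[Theorem A]{ABBR}. Let $V=\sum m_\Gamma\Gamma$ be the divisor of $df:f^*\omega_{\cX}(D)\to\omega_{\cY}(E)$. It is vertical and effective, and $m_\Gamma>0$ precisely when $f$ is inseparable on $\Gamma$. We have to show that $V=0$.

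For $b\in\Gamma$, let $\lambda(b)$ be the order at $b$ of the restriction of $\varpi^{-m_\Gamma}df$ to $\Gamma$. It is zero unless $b$ is a node. If $b$ is a node of thickness $j$ joining $\Gamma$ to $\Gamma'$, then $\lambda(b)=(m_{\Gamma'}-m_\Gamma)/j$.

Suppose that $V\neq0$, and choose $\Gamma$ with $m_\Gamma$ maximal. Then $\lambda\leq0$ on $\Gamma$. Since $d<2p$, the map $\Gamma\to f(\Gamma)\cong\PP^1$ is purely inseparable of degree $p$, and $f$ is separable on the other components over $f(\Gamma)$.

With at most three exceptions, each special point $f(b)$ of $f(\Gamma)$ is the attaching point of a tree of rational curves without marked points. For such a point $b\in\Gamma$, let $U$ be the connected component containing $b$ of the preimage of this tree. It meets the components over $f(\Gamma)$ in nodes $b=b_1,\dots,b_l$, with local degrees $d_1=p,d_2,\dots,d_l$. We compute $\lambda(b_i)$ on these components; thus $\lambda(b_i)\geq0$ for $i>1$. As $\omega_{\cX}$ has degree $-1$ on the tree,
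\[-\sum_i\lambda(b_i)=V\cdot U=2p_a(U)-2+l+\sum_id_i\geq p-1.\]
Hence $\lambda(b)\leq1-p$.

Choose coordinates $s$ on $f(\Gamma)$ and $t$ on $\Gamma$ such that $s=t^p$ and the exceptional points are among $0,1,\infty$. Lift them to rational functions $\tilde s$, $\tilde t$ on $\cX$, $\cY$. Let $u\in k(t)^\times$ be the reduction of $\varpi^{-m_\Gamma}\partial_{\tilde t}\tilde s$. We have $\partial_{\tilde t}^{\,p}=0$, since the generic fibre has characteristic $p$. So $\partial_t^{p-1}u=0$, and $u$ is the derivative of a rational function.

At a finite point $b$ we have $\ord_bu=\lambda(b)+p-1$ if $b$ is special, and $\ord_bu=0$ otherwise. Likewise $-\ord_\infty u$ is $p-1-\lambda(\infty)$ or $2p-2$. Thus $u$ has order at most $p-1$ at $0$ and $1$, no other finite zero, and a pole of order at least $p-1$ at $\infty$. It follows that $Q=t^p(t-1)^p/u$ is a polynomial of degree $q\leq p+1$ vanishing at $0$ and $1$. Moreover $1/Q$ is a derivative.

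The roots of $Q$ have multiplicity at most $p$. So we can integrate the partial fractions of $1/Q$ term by term. This gives a primitive $G$ with $G(\infty)=0$ and $\deg G\leq q-2<p$. The order of vanishing $j$ of $G$ at $\infty$ is then prime to $p$, so $G'=1/Q$ vanishes there to order exactly $j+1$. Hence $q-1=j\leq\deg G\leq q-2$, a contradiction.
\end{proof}

For conjugacy classes $\mu,\nu,\xi$ of $S_d$, let $N_p(\mu,\nu,\xi)$ be the number of covers of $(\PP^1;0,1,\infty)$ in characteristic $p$ with these ramification types. It vanishes unless all three classes are \emph{$p$-regular}, that is, have no cycle of length $p$. Let $N_0$ be the corresponding number in characteristic zero. Grothendieck's specialization theorem \cite[XIII]{SGA1} gives $N_p\leq N_0$.

Covers with tame admissible reduction are equivalent to collections of covers of the normalized components, together with an identification of the covers induced on the two branches at each node \cite{Saidi, Hel}. So by Lemma \ref{lem:degen}, the number of covers of the geometric generic fibre of $(\cX_0,D)$ with given types along $D$ is
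\begin{equation}\label{eq:glue}
\sum_{(\mu_a)}\ \prod_{\text{nodes }a}z_{\mu_a}\prod_{\text{components}}N_p(\text{the three adjacent classes}).
\end{equation}
Here one class $\mu_a$ is chosen for each node, and $z_\mu$ is the order of the centralizer of an element of $\mu$. The same formula holds in characteristic zero with $N_0$.

Give the real class functions on $S_d$ their usual inner product, and put
\[T(f_1,f_2,f_3)=\frac1{d!}\sum_{\mu,\nu,\xi}N_p(\mu,\nu,\xi)f_1(\mu)f_2(\nu)f_3(\xi).\]
Since $N_p\leq N_0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
|T(f_1,f_2,f_3)|\leq\frac1{d!^2}\sum_{x,y\in S_d}|f_1(x)f_2(y)f_3(xy)|\leq\|f_1\|\,\|f_2\|\,\|f_3\|.
\end{equation}
Note that $T(1,1,1)$ is the proportion of three point covers that survive in characteristic $p$.

\begin{lemma}\label{lem:three}
We have $T(1,1,1)\leq\frac12+\sqrt{2/(\log p-1)}$.
\end{lemma}
\begin{proof}
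Let $\cA$ be the space of class functions supported on $p$-regular classes. Define a commutative product on $\cA$ by $\langle f_1*f_2,f_3\rangle=T(f_1,f_2,f_3)$. By \eqref{eq:glue}, the number $d!^2\langle f_1*f_2,f_3*f_4\rangle$ counts the covers of the generic four-pointed line, weighted by the $f_i$. It is therefore symmetric in the $f_i$, and $*$ is associative. The unit $\epsilon$ is $d!$ times the indicator function of the identity, so $\langle f,\epsilon\rangle=f(1)$.

Let $\tau$ be the class of transpositions. In characteristic zero, each component of a cover of type $(\mu,\tau,\nu)$ is given by $z^a$ or by $(cz^a(1-z)^b)^{\pm1}$, where $a$, $b$ and $a+b$ are cycle lengths of $\mu$ or $\nu$. If $\mu$ and $\nu$ are $p$-regular, these maps have good reduction, so $N_p(\mu,\tau,\nu)=N_0(\mu,\tau,\nu)$. Put $(Lf)(x)=\sum_{y\in\tau}f(xy)$, and let $L_{\cA}:\cA\to\cA$ be $L$ followed by orthogonal projection. We have shown that $L_{\cA}$ is multiplication by an element of $\cA$, namely $d!$ times the indicator function of $\tau$.

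We now find the top eigenvector of $L_{\cA}$. The operator $L$ multiplies an irreducible character by the sum of the contents of its diagram. Its largest eigenvalue $c_0=\binom d2$ is simple, and the others are at most $c_0-d$. Put
\[r=d-p,\qquad M=\{r+1,\dots,d\}\setminus\{p\}.\]
There are $p$ ways to add a rim hook of length $p$ to the diagram $(r)$. They are indexed by $m\in\{0\}\cup M$, the hook having contents $r-m,\dots,d-1-m$. Let $\chi_m$ be the resulting character multiplied by the sign of the hook. Then $\chi_0=1$ and $L\chi_m=(c_0-pm)\chi_m$. By the Murnaghan--Nakayama rule, each $\chi_m$ equals $1$ on the classes that are not $p$-regular, and $\theta=1+\sum_{m\in M}\chi_m$ vanishes on the $p$-regular classes.

Choose $\sigma$ with $0<\sigma<\min M$ such that the positive numbers $y_m=\sigma/(m-\sigma)$, for $m\in M$, have sum $1$. Put
\[\phi=1-\sum_{m\in M}y_m\chi_m.\]
Then $\phi\in\cA$ and $(L-c_0+p\sigma)\phi=p\sigma\theta$. So $\phi$ is an eigenvector of $L_{\cA}$ with eigenvalue $c_0-p\sigma$. From $1=\sum y_m>(p-1)\sigma/(d-\sigma)$ we get $p\sigma<d$. By the min-max principle this eigenvalue is simple. By associativity, $f*\phi$ is then a multiple $\ell(f)\phi$ of $\phi$ for every $f\in\cA$. Pairing with $\epsilon$ gives $\ell(f)\phi(1)=\langle f,\phi\rangle$. Taking for $f$ the projection of the constant function $1$, we obtain
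\begin{equation}\label{eq:T}
T(1,\phi,1)=1/\phi(1).
\end{equation}

A product of at most $p-2$ transpositions is $p$-regular, so $(L^j\theta)(1)=0$ for $j\leq p-2$. Hence the left side of
\[\frac1z+\sum_{m\in M}\frac{\chi_m(1)}{z-m}=\frac1z\prod_{m\in M}\frac m{m-z}\]
is $O(z^{-p})$ at infinity, and the identity follows by comparing residues at $0$. Setting $z=\sigma$ gives $\phi(1)=\prod(1+y_m)\geq2$.

Finally, $y_m\leq1$ implies $\sigma\leq m/2$, and so $y_m\leq2\sigma/(r+1)$. On the other hand,
\[1\geq\sum_{m\in M}\frac\sigma m\geq\frac\sigma{r+1}\sum_{j=2}^p\frac1j\geq\frac{\sigma(\log p-1)}{r+1}.\]
Therefore $\|1-\phi\|^2=\sum y_m^2\leq\max y_m\leq2/(\log p-1)$. The lemma now follows from \eqref{eq:CS} and \eqref{eq:T}.
\end{proof}

\begin{prop}\label{prop:count}
Fix $g\geq2$ and let $d\to\infty$.
\begin{enumerate}
\item If $X$ is a projective curve of genus $g$ over $\Qbar$, there are $(2+o(1))\,d!^{2g-1}$ continuous homomorphisms $\pi_1(X)\to S_d$ with transitive image.
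\item Uniformly in the primes $p$ with $d/2<p\leq d$ and the projective curves $X_0$ of genus $g$ over $\Fbar$, we have $\#\Hom(\pi_1(X_0),S_d)\leq(1+o(1))\,d!^{2g-1}$.
\end{enumerate}
\end{prop}
\begin{proof}
By \cite[Theorem 1.1]{LS}, the sum of $1/\chi(1)$ over the non-linear irreducible characters of $S_d$ tends to $0$. By Frobenius's formula, the number of all homomorphisms in (1) is
\[d!^{2g-1}\sum_\chi\chi(1)^{2-2g}=(2+o(1))\,d!^{2g-1}.\]
Summing over invariant subsets, we see that the proportion of intransitive ones is $O\bigl(\sum_{0<j<d}\binom dj^{2-2g}\bigr)=o(1)$. This proves (1), which is well known.

For (2), the specialization theorem allows us to replace $X_0$ by the geometric generic curve of genus $g$ in characteristic $p$. This curve degenerates to any stable curve of genus $g$. Choose a totally degenerate one having a smooth component whose complement is connected. In \eqref{eq:glue}, replace $N_p$ by $N_0$ at all other components. Summing over the nodes between them gives the number of covers, in characteristic zero, of a curve of genus $g-2$ with three marked points of types $\mu,\nu,\xi$. By Frobenius's formula this number is
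\[\frac{d!^{2g-3}}{z_\mu z_\nu z_\xi}\sum_\chi\frac{\chi(\mu)\chi(\nu)\chi(\xi)}{\chi(1)^{2g-3}}.\]
Using \eqref{eq:CS} for the non-linear characters, we find that
\[\frac{\#\Hom(\pi_1(X_0),S_d)}{d!}\leq d!^{2g-2}\sum_\chi\frac{T(\chi,\chi,\chi)}{\chi(1)^{2g-3}}\leq d!^{2g-2}\bigl(2\,T(1,1,1)+o(1)\bigr).\]
We conclude by Lemma \ref{lem:three}.
\end{proof}

\section{Covers with bad reduction}
The previous section provides many covers with bad reduction. We now show that their different cannot be small, provided that the base curve is defined over an unramified field. The proof transfers the cover to equal characteristic, in the spirit of Deligne \cite{Del} and Elkik \cite{Elk}.

Let $p$ be odd, let $k=\Fbar$, and let $\cX$ be a smooth projective curve over the Witt ring $W(k)$ with closed fibre $X_0$. Let $R$ be the ring of integers of a finite extension of $W(k)[1/p]$. Let $\varpi$ be a uniformizer of $R$, and write $pR=\varpi^\ell R$.

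\begin{lemma}\label{lem:gap}
Let $\cY$ be the normalization of $\cX_R$ in a finite \'etale cover of its generic fibre. Suppose that the closed fibre of $\cY$ is reduced, and that the different of $\cY\to\cX_R$ divides $\varpi^m$ at each generic point of this fibre. If $3m<\ell$, then $\cY\to\cX_R$ is \'etale.
\end{lemma}
\begin{proof}
The morphism is flat, as $\cY$ is a normal surface and $\cX_R$ is regular. Over a small affine open $\Spec A$ it is given by an algebra $B$ with an $A$-basis $(b_i)$. Let $(b_i^*)$ be the dual basis for the trace form. Since $B$ is normal, the hypothesis gives $\varpi^mb_i^*\in B$. Thus $\varpi^m$ times the separability idempotent $\sum b_i\otimes b_i^*$ lies in $B\otimes_AB$. So multiplication by $\varpi^m$ on the bimodule $B$ factors through $B\otimes_AB$. This remains true for $B_0=B/\varpi^{m+1}$ over $A/\varpi^{m+1}$. Hence
\begin{equation}\label{eq:HH}
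\varpi^m\text{ kills the Hochschild cohomology }H^j(B_0,B_0)\text{ for }j\geq1.
\end{equation}

Let $\cX'=X_0\times_k\Spec k[[\varpi]]$. Since $\cX$ is defined over $W(k)$, the schemes $\cX_R$ and $\cX'$ agree modulo $\varpi^\ell$. We will construct a finite flat $\cY'\to\cX'$ which agrees with $\cY$ modulo $\varpi^{m+1}$.

Put $A'=(A/\varpi)[[\varpi]]$. Lift the multiplication of $B/\varpi^\ell$ to a commutative bilinear product on a free $A'$-module $B'$. Suppose that
\[(xy)z-x(yz)=\varpi^na(x,y,z)\]
with $n\geq\ell$. The pentagon identity shows that $a$ defines a $3$-cocycle of $B_0$. By \eqref{eq:HH} there is a bilinear map $c$ with $\partial c\equiv\varpi^ma$ modulo $\varpi^{m+1}$. Since $a(x,y,z)=-a(z,y,x)$ and $p$ is odd, we may replace $c$ by its symmetric part. Add $\varpi^{n-m}c$ to the product. The result is associative modulo $\varpi^{n+1}$, because $2(n-m)\geq n+1$. In the limit we obtain a commutative associative algebra $B'$ which agrees with $B$ modulo $\varpi^{\ell-m}$. It has a unit, since multiplication by a lift of $1$ is bijective.

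On an overlap of two opens we have two such algebras. Lift their identification modulo $\varpi^{\ell-m}$ to a linear isomorphism. If it is multiplicative modulo $\varpi^n$, with $n\geq\ell-m\geq2m+1$, its defect divided by $\varpi^n$ is a $2$-cocycle of $B_0$. By \eqref{eq:HH}, a correction divisible by $\varpi^{n-m}$ makes it multiplicative modulo $\varpi^{n+1}$. In the limit we obtain an algebra isomorphism inducing the given identification modulo $\varpi^{m+1}$.

Such an isomorphism is unique. Indeed, if two of them agree modulo $\varpi^n$ with $n\geq m+1$, their difference divided by $\varpi^n$ defines a derivation of $B_0$. It is killed by $\varpi^m$, so the two agree modulo $\varpi^{n+1}$. The algebras $B'$ therefore glue, and Grothendieck's existence theorem provides $\cY'$.

The matrix $H$ of the trace form of $B$ satisfies $HS=\varpi^m$ for some matrix $S$ over $A$. So the matrix $H'$ for $B'$ satisfies $H'S'\equiv\varpi^m$ modulo $\varpi^{m+1}$ for some matrix $S'$ over $A'$. Hence $\det H'$ divides a power of $\varpi$, and $\cY'\to\cX'$ is \'etale on the generic fibre.

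The fundamental group of $X_0$ is invariant under extension of algebraically closed fields \cite[X.1.8]{SGA1}. Thus, after a finite extension of $k[[\varpi]]$, the generic fibre of $\cY'$ comes from an \'etale cover $Y_0\to X_0$. After this extension $\cY'$ is normal, since it is flat with smooth generic fibre and reduced closed fibre. It is therefore the constant family with fibre $Y_0$. So the closed fibre of $\cY$ is \'etale over $X_0$, and the lemma follows by flatness.
\end{proof}

\section{Proofs of the theorems}
We begin with the upper bounds.

\begin{proof}[Proof of Theorem \ref{thm:all}]
It suffices to prove the second inequality, and we may assume that $g_Y\geq1$. Take the isogeny of Lemma \ref{lem:isog}. The map $\gamma=\beta\circ\pi_X:\overline C\to\PP^1$ is \'etale outside $S=\{a_1,\dots,a_s,\infty\}$. Put $P=\prod(t-a_i)$ and $\eta=\gamma^*(dt/P)$. The form $\eta$ has no zeros over $\mathbb A^1$. So for a holomorphic form $\alpha$ on $\overline Y$, the function $u_\alpha=\pi_Y^*\alpha/\eta$ is integral over $\Qbar[t]$.

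Infinitely many points of $C$ lie over roots of unity outside $S$. Among them choose $c_1,\dots,c_{g_Y}$ such that the linear forms $\alpha\mapsto u_\alpha(c_j)$ are independent. Let $K$ be a number field over which everything is defined and $\overline Y$ has a semistable model $\cY$. Put $M_v=\prod_i\max(1,|a_i|_v)$.

Let $v$ be a place above $p$, extended to $\Qbar$, and let $\alpha\in H^0(\cY,\omega_{\cY})$. Let $y$ be a vertical place of $C$ over the $v$-adic Gauss norm of $\Qbar(t)$. Then $\|\eta\|_y=\exp(-\delta_\gamma(y))/M_v$, and $\|\pi_Y^*\alpha\|_y\leq1$ by \eqref{eq:int}. So $|u_\alpha|_y\leq M_v\exp(w_p(\gamma))$. The $i$-th coefficient of the characteristic polynomial of $u_\alpha$ is thus a polynomial in $t$ of Gauss norm at most $(M_v\exp(w_p(\gamma)))^i$. Specializing $t$ to $\gamma(c_j)$ gives
\[|u_\alpha(c_j)|_v\leq M_v\exp(w_p(\gamma)).\]

Let $v$ be archimedean. Put $\zeta=\gamma(c_j)$ and $\rho=\min_i|\zeta-a_i|_v$. The open disc of radius $\rho$ around $\zeta$ lifts isomorphically to a neighbourhood of $c_j$. The mean value inequality gives
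\[\pi\rho^2\,|u_\alpha(c_j)/P(\zeta)|_v^2\leq\deg\pi_Y\cdot\|\alpha\|_v^2.\]
As $|P(\zeta)|_v\leq2^{s-1}M_v\rho$, we get $|u_\alpha(c_j)|_v\leq2^{s-1}M_v\sqrt{\deg\pi_Y}\,\|\alpha\|_v$.

We apply Hadamard's inequality and the product formula to the determinant of our linear forms. This yields
\[\frac{h_{\Fal}(Y)}{g_Y}\leq\sum_ih(a_i)+w(\gamma)+(s-1)\log2+\frac12\log\deg\pi_Y.\]
Write $b=\deg\beta$. Since $X$ contains $\beta^{-1}(\PP^1\setminus S)$, we have $1\leq|e(X)|\leq(s-1)b$. By Lemma \ref{lem:w}, $w(\gamma)\leq\psi(b)+w(\pi_X)$. Treating $b=1$ and $b\geq2$ separately, one checks that $\psi(b)+(s-1)\log2\leq1.4(s-1)b$. Lemma \ref{lem:isog} now gives
\[\frac{h_{\Fal}(Y)}{g_Y}\leq\sum_ih(a_i)+2(s-1)b+51|e(Y)|+425,\]
and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
Take the isogeny of Lemma \ref{lem:isog}. By Lemmas \ref{lem:comp} and \ref{lem:cover},
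\[\frac{h_{\Fal}(Y)}{g_Y}\leq h_{\hyp}(Y)\leq h_{\hyp}(C)\leq h_{\hyp}(X)+w(\pi_X)\leq\frac{3h_{\Fal}(X)}{g_X-1}+48|e(Y)|+297.\]
Since $|e(Y)|\geq2$, this proves the inequality.

To see that the coefficient is optimal, fix $g\geq2$, an integer $l\geq2$, and a squarefree polynomial $P$ of degree $2g+1$. Let $Y_t$ be the projective curve with equation $y^2=(x-t)P(x)$. Let $X_t\to Y_t$ be its maximal abelian \'etale cover of exponent $l$, which has degree $N=l^{2g}$. Both families extend to stable families over a finite cover of the projective $t$-line. Let $\lambda$, $\kappa$, $\delta$ denote the degree of the Hodge bundle, the self-intersection of the dualizing sheaf and the degree of the boundary, so that $12\lambda=\kappa+\delta$.

The singular fibres of the first family are irreducible with one node. Hence $\lambda_Y>0$ and $\kappa_Y=(4-4/g)\lambda_Y$ by \cite[Section 4]{CH}. We have $\kappa_X=N\kappa_Y$. Over each node lie $N/l$ nodes, each with ramification index $l$, so $\delta_X=N\delta_Y/l^2$. Therefore
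\[\frac{3\lambda_X}{g_X-1}=\frac{\lambda_Y}g\Bigl(1+\frac{\delta_Y}{l^2\kappa_Y}\Bigr),\]
where $\delta_Y/\kappa_Y$ depends only on $g$. The Faltings height is a height for the Hodge bundle up to a logarithmic error \cite{Fa}. So, as $h(t)\to\infty$, both Faltings heights tend to infinity and $h_{\Fal}(X_t)/h_{\Fal}(Y_t)\to\lambda_X/\lambda_Y$. Taking $l$ large rules out any coefficient smaller than $3$.
\end{proof}

We can now prove that quadratic growth occurs in every isogeny class.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Suppose first that $X$ is projective of genus $g$. A connected \'etale cover $Y$ of degree $d$ has $g_Y-1=d(g-1)$. By Lemmas \ref{lem:w}, \ref{lem:comp} and \ref{lem:cover},
\[h_{\Fal}(Y)\leq g_Y\bigl(h_{\hyp}(X)+\psi(d)\bigr)=(1+o(1))(g-1)d^2.\]

For the lower bound, fix a model of $X$ over a number field $K_0$. Take $d$ so large that every prime $p>d/2$ is odd and unramified in $K_0$, and that $X$ has good reduction above it. Let $K\supset K_0$ be a number field over which all covers of degree $d$ are defined and have stable reduction.

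Let $v$ be a place of $K$ above a prime $p$ with $d/2<p\leq d$, extended to $\Qbar$. At $v$, the curve $X$ has a smooth model $\cX$ over $W(\Fbar)$. Let $X_0$ be its closed fibre. A cover which extends to an \'etale cover of some $\cX_R$ is given by a homomorphism that factors through the specialization map $\pi_1(X)\to\pi_1(X_0)$. Each subgroup of index $d$ corresponds to $(d-1)!$ transitive homomorphisms. So by Proposition \ref{prop:count}, for a proportion at least $\frac12-o(1)$ of these subgroups the cover $f:Y\to X$ does not extend in this way. This estimate is uniform in $v$.

For such a cover, the normalization of $\cX_R$ in $Y$ has reduced closed fibre when $R$ is large, because it is dominated by the stable model of $Y$. By Lemma \ref{lem:gap} there is a vertical place $y$ over $X_0$ with $\delta_f(y)\geq\frac13\log p$. Its residue extension is inseparable, and so has degree at least $p$.

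We now average Lemma \ref{lem:cover} over the subgroups of index $d$. Recall that $\sum_{v\mid p}n_v=1$. By the prime number theorem, the mean of $h_{\hyp}(Y)$ is at least
\[h_{\hyp}(X)+\frac1{2d}\Bigl(\frac12-o(1)\Bigr)\sum_{d/2<p\leq d}\frac{p\log p}3=\Bigl(\frac1{32}-o(1)\Bigr)d.\]
By Lemma \ref{lem:comp} we have $h_{\Fal}(Y)\geq\frac13d(g-1)(h_{\hyp}(Y)-15)$. So the mean of $h_{\Fal}(Y)$ is at least $(\frac1{96}-o(1))(g-1)d^2$.

Finally, let $X$ be any hyperbolic curve. The upper bound $500n^2$ for large $n$ follows from Theorem \ref{thm:all}, as $g_Y\leq1+|e(Y)|/2$. For the lower bound, fix a connected finite \'etale cover $X'\to X$ with $g_{X'}\geq2$, and put $d=\lfloor n/|e(X')|\rfloor$. For large $n$, we have just shown that $\overline{X'}$ has a connected \'etale cover $\overline Y$ of degree $d$ with $h_{\Fal}(\overline Y)\geq d^2/100$. The preimage $Y$ of $X'$ in $\overline Y$ is a finite \'etale cover of $X$ with $|e(Y)|\leq n$. We may therefore take $c_X=1/(101\,e(X')^2)$.
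\end{proof}

\end{document}
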